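\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[unicode]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GR}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\free}{\mathrm{free}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Three congruent Borel sets]{On partitions of certain even-dimensional spheres into three congruent Borel sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mycielski asked whether the sphere can be cut into congruent pieces without the axiom of choice, and Wagon asked whether it can be cut into three congruent measurable pieces. We show that every sphere of even dimension at least $14$ is the disjoint union of three Borel sets that are congruent by rotations. This settles the three-piece case of Mycielski's question in all dimensions other than $2,4,\ldots,12$.
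\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Background}
Let $d\ge1$ and $r\ge2$ be integers, and let $S^d$ be the unit sphere in $\RR^{d+1}$. An \emph{$r$-division} of $S^d$ is a partition of $S^d$ into $r$ sets, any two of which are carried onto each other by an element of $\SO(d+1)$. No exceptional points are allowed. If $d$ is odd then a cyclic group of order $r$ acts freely on $S^d$, and there are obvious $r$-divisions with Borel pieces.

If $d$ is even then every rotation has a fixed point, so there is no $2$-division. Divisions with $r\ge3$ were constructed with the axiom of choice by Robinson (see \cite{Rob47} and theorem~6.6 in \cite{TW16}). They cannot be very simple. Since the Euler characteristic is $2$, the pieces cannot be semialgebraic, and the rotations cannot generate a finite group \cite{CGP}. Mycielski \cite{Myc57} asked whether $S^2$ can be divided without the axiom of choice, and Wagon asked for a $3$-division of $S^2$ with Lebesgue measurable pieces (question~5.15 in \cite{TW16}). We consider the following form of the problem.

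\begin{question}\label{Q}
For which even $d$ does $S^d$ have a $3$-division with Borel pieces?
\end{question}

We refer to \cite{CGP} for an account of what is known. The results of Conley, Marks, and Unger \cite{CMU20} give pieces with the property of Baire. Conley, Greb\'ik, and Pikhurko \cite{CGP} show that generic rotations never admit measurable pieces. For even $d\ge4$ one gets Lebesgue measurable pieces by applying Robinson's theorem to a copy of $S^2$ in $S^d$, which is a null set. Both of the positive results appeal to the axiom of choice on a negligible set, and to our knowledge question~\ref{Q} has not been answered for any even $d$. Our main result answers it for all but six of them.

\begin{theorem}\label{MAIN}
If $d\notin\{2,4,6,8,10,12\}$ then $S^d$ has a $3$-division with Borel pieces.
\end{theorem}

The existence of three rotations and of a Borel code for such a piece is a $\Sigma^1_2$ statement. By Shoenfield's absoluteness theorem, the existence of a $3$-division in these dimensions is therefore a theorem of ZF. Our method does not reach the six excluded dimensions. In particular, it does not answer Wagon's question for $S^2$.

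\subsection{The method}
Perfect matchings in the trivalent graph of an action of $\ZZ/3*\ZZ/2$ give $3$-divisions away from the fixed points of elements of order three. We choose three rotations of $\RR^3\otimes\RR^5$ that generate such a group in two different ways, one on each tensor factor. The points at which both constructions fail are governed by a single countable set, and this set can be divided by hand.

It remains to find Borel perfect matchings, which by a theorem of Marks \cite{Mar16} need not exist in a trivalent Borel forest. Off a null set we follow Lyons and Nazarov \cite{LN11} (see \cite{CL17} for non-bipartite graphs and \cite{GMP22} for rotations). To treat the null set, we show by the method of Bourgain and Gamburd \cite{BG08} that compact null sets span subgraphs of subexponential growth. Related ideas are the restricted spectral gap of \cite{BISG17} and the link between expansion of small sets and hyperfiniteness in \cite{GL26}. We pass from compact null sets to arbitrary ones by a random threshold, an idea due to Slutsky \cite{Slu26}, and we conclude with a variant of an argument of Conley and Miller \cite{CM17}.

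\section{Dividing \texorpdfstring{$S^d$}{Sd} by dividing \texorpdfstring{$S^{14}$}{S14}}\label{secRed}

Throughout, $G=\SO(3)$, and $\vol$ denotes the invariant probability measure on $G$ or on a quotient of $G$. Let $\Gamma$ be the subgroup of $G$ generated by
\[
\rho=\begin{pmatrix}0&0&1\\1&0&0\\0&1&0\end{pmatrix}
\qquad\text{and}\qquad
\sigma=\frac15\begin{pmatrix}-3&4&0\\4&3&0\\0&0&-5\end{pmatrix},
\]
which have orders three and two. Define three elements of $\Gamma\times\Gamma$ by
\[
a_1=(1,1),\qquad a_2=(\sigma\rho,\rho),\qquad a_3=(\rho^2,\sigma\rho^2).
\]
A \emph{solution} on a $(\Gamma\times\Gamma)$-set $\Omega$ is a function $f\colon\Omega\to\{0,1\}$ such that
\begin{equation}\label{eqSol}
f(a_1\omega)+f(a_2\omega)+f(a_3\omega)=1\qquad\text{for all }\omega\in\Omega.
\end{equation}
This says that the three sets $a_i^{-1}\{f=1\}$ partition $\Omega$.

Let $\RR^3$ and $\RR^5$ be the irreducible orthogonal representations of $G$ of those dimensions. The connected group $G\times G$ acts by rotations on the unit sphere $S^{14}$ of $\RR^3\otimes\RR^5$.

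\begin{theorem}\label{MAINa}
There is a Borel solution on $S^{14}$.
\end{theorem}

Theorem~\ref{MAIN} follows from this by a standard lifting (see \cite{TW16}, \cite{CGP}). Suppose that the sets $g_1A,g_2A,g_3A$ partition the unit sphere of a Euclidean space $V$. Let $A'$ consist of $A\times\{0\}$ together with the unit vectors $(v,z)\in V\oplus\CC$ such that $z\ne0$ and $0\le\arg z<2\pi/3$. The images of $A'$ under the rotations $g_j\oplus e^{2\pi ij/3}$ partition the unit sphere of $V\oplus\CC$. Starting from $V=0$ we get all odd $d$, and starting from theorem~\ref{MAINa} we get all even $d\ge14$. The rest of the article proves theorem~\ref{MAINa}.

\section{Combinatorics}\label{secComb}

We use the basic facts about Borel sets in \cite{Kec95} without comment. A path is \emph{augmenting} for a matching if it joins two distinct uncovered vertices and its edges lie alternately outside and inside the matching. We need the following result of Elek and Lippner \cite{EL10}, in the form in which it is used in \cite{LN11} and \cite{GMP22}.

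\begin{lemma}\label{lemEL}
A measure-preserving Borel graph of bounded degree on a standard probability space has Borel matchings $M_0,M_1,\ldots$ with the following properties. The matching $M_n$ has no augmenting path of length less than $2n$. If $u_n$ is the measure of the set of vertices not covered by $M_n$, then the set of vertices incident to $M_{n-1}\triangle M_n$ has measure at most $2nu_{n-1}$.
\end{lemma}

The remaining lemmas of this section are proved directly.

\begin{lemma}\label{lemFree}
The group $\Gamma$ is the free product $\langle\rho\rangle*\langle\sigma\rangle$, and it is dense in $G$.
\end{lemma}

\begin{proof}
Every non-trivial element of the free product is conjugate to $\rho^{\pm1}$, to $\sigma$, or to a word $w=\sigma\rho^{i_1}\cdots\sigma\rho^{i_k}$ with $k\ge1$ and $i_j\in\{1,2\}$. Let $v=(1,2,0)^T$. Then $5\sigma=2vv^T-5I$ and $v^T\rho v=v^T\rho^2v=2$, so
\[
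5^k\tr w\equiv4^k\pmod5 .
\]
Hence $\tr w\notin\ZZ$ and $w\ne1$. Density follows because every proper closed subgroup of $G$ is virtually abelian.
\end{proof}

By the Kurosh subgroup theorem, the abelian subgroups of $\Gamma$ are cyclic, and the virtually abelian ones are cyclic or infinite dihedral.

With a $\Gamma$-set $X$ we associate a graph $\GR(X)$. Its vertices are the orbits $[x]=\{x,\rho x,\rho^2x\}$, and each orbit $\{x,\sigma x\}$ is an edge joining $[x]$ to $[\sigma x]$. We regard $x$ as the half of this edge that is attached to $[x]$. A \emph{perfect matching} of $X$ is a set $M\subseteq X$ such that
\begin{equation}\label{eqPM}
\sigma M=M\qquad\text{and}\qquad \one_M(x)+\one_M(\rho x)+\one_M(\rho^2x)=1\quad\text{for all }x\in X.
\end{equation}
Perfect matchings and solutions both pull back along equivariant maps. If the action is free then $\GR(X)$ is a trivalent forest, and \eqref{eqPM} describes its perfect matchings in the usual sense.

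Let $Z=\Gamma/\langle\rho\rangle$, and let $o\in Z$ be the trivial coset. Then $\GR(Z)$ is a tree in which the root $[o]=\{o\}$ has degree one and all other vertices have degree three. Since $\rho o=o$, no subset of $Z$ satisfies \eqref{eqPM}. The next two lemmas show that there is nevertheless a solution on $Z\times Z$. Put
\[
\tau=\sigma\rho^2\qquad\text{and}\qquad\alpha=\sigma\rho^{-1}\sigma\rho,
\]
so that $\alpha\rho=\tau^2$ and $\sigma\alpha\sigma=\alpha^{-1}$.

\begin{lemma}\label{lemPhi}
There is a function $\varphi\colon Z\to\{0,1\}$ such that, for all $y\in Z$,
\[
\varphi(\alpha^2y)=\varphi(y)\qquad\text{and}\qquad\varphi(y)+\varphi(\tau y)+\varphi(\tau^2y)=1.
\]
\end{lemma}

\begin{proof}
We construct $s=(A,B,C,D)\colon Z\to\{0,1\}^4$ such that, for all $y\in Z$,
\begin{gather}
s(\sigma y)=(B(y),A(y),D(y),C(y)),\label{eqa}\\
s(\rho^{-1}\sigma\rho y)=(D(y),C(y),B(y),A(y)),\label{eqb}\\
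A(y)+C(\rho y)+B(\rho^2y)=1.\label{eqc}
\end{gather}
Then $\varphi=A$ is as required. Indeed, \eqref{eqa} and \eqref{eqb} give $s(\alpha y)=(C(y),D(y),A(y),B(y))$, so $s(\alpha^2y)=s(y)$. Moreover $\varphi(\tau y)=B(\rho^2y)$ and $\varphi(\tau^2y)=\varphi(\alpha\rho y)=C(\rho y)$.

Condition \eqref{eqc} concerns a single vertex of $\GR(Z)$. An edge $\{y,\sigma y\}$ carries the instances of \eqref{eqa} at $y$ and $\sigma y$, which are equivalent, and the instances of \eqref{eqb} at $\rho^{-1}y$ and $\rho^{-1}\sigma y$, which are also equivalent. We define $s$ one vertex at a time, moving away from the root, and we maintain the condition
\begin{equation}\label{eqd}
D(\rho^{-1}y)+D(y)\le1\quad\text{for every half-edge $y$ that leads away from the root.}
\end{equation}
Put $s(o)=(1,0,0,0)$. Then \eqref{eqc} and \eqref{eqd} hold at the root.

Suppose that $s$ is defined at the vertex $[y]$ and that $y$ leads away from the root. For $i\in\{0,1,2\}$ write $s(\rho^{i-1}y)=(A_i,B_i,C_i,D_i)$. Let $y_i=\rho^{i-1}\sigma y$ be the three half-edges at the next vertex, and put
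\begin{align*}
s(y_0)&=(D_0,\ C_0,\ B_0,\ A_0),\\
s(y_1)&=(B_1,\ A_1,\ D_1,\ C_1),\\
s(y_2)&=(C_2,\ 1-D_0-D_1,\ A_2,\ 0).
\end{align*}
All entries lie in $\{0,1\}$ by \eqref{eqd}. The first two lines are \eqref{eqb} and \eqref{eqa} for the edge that we have crossed. The left side of \eqref{eqc} at $y_0$, $y_1$, and $y_2$ is, respectively,
\[
D_0+D_1+(1-D_0-D_1),\qquad B_1+A_2+C_0,\qquad C_2+B_0+A_1.
\]
The first sum is $1$, and so are the other two by \eqref{eqc} at $\rho y$ and $\rho^{-1}y$. The half-edges that lead onward are $y_2$ and $y_0$, and they satisfy \eqref{eqd} because $D(y_2)=0$.
\end{proof}

\begin{lemma}\label{lemZZ}
There is a solution on $Z\times Z$.
\end{lemma}

\begin{proof}
If we write $f_x(y)=f(x,y)$ then \eqref{eqSol} becomes
\begin{equation}\label{eqSol2}
f_x(y)+f_{\sigma\rho x}(\rho y)+f_{\rho^2x}(\tau y)=1.
\end{equation}
Let $\varphi$ be as in lemma~\ref{lemPhi}. Define $p_k\in Z$ and $b_k\colon Z\to\{0,1\}$ by $p_1=\sigma o$, $b_1=\varphi\circ\alpha$, and
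\[
(p_{k+1},b_{k+1})=\begin{cases}(\rho^{-1}\sigma\rho p_k,\ b_k\circ\sigma)&\text{if $k$ is odd,}\\(\sigma p_k,\ b_k\circ\alpha)&\text{if $k$ is even.}\end{cases}
\]
Since $\sigma$ inverts $\alpha$, we have $b_k\circ\alpha^2=b_k$ for all $k$. The vertices $[o],[p_1],[p_2],\ldots$ form a ray in $\GR(Z)$, whose half-edges are $o$ and all the $p_k$ and $\rho p_k$. On these we put
\[
f_o=\varphi,\qquad f_{p_k}=b_k,\qquad f_{\rho p_k}=1-b_k\circ\tau.
\]
Deleting the vertices of the ray leaves a union of infinite rooted binary trees. Choose a perfect matching $M$ of these trees, greedily from their roots. For every half-edge $x$ that is not on the ray, let $f_x$ be the constant $1$ if the edge of $x$ is in $M$, and the constant $0$ otherwise.

Equation \eqref{eqSol2} holds when $[x]$ is not on the ray, since $M$ contains exactly one of the three edges at $[x]$. For $x=o$ its left side is $\varphi(y)+\varphi(\tau^2y)+\varphi(\tau y)=1$. For the other vertices of the ray, note that
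\[
f_{\sigma p_k}=b_k\circ\alpha,\qquad f_{\sigma\rho p_k}=1-b_k\circ\sigma\tau=1-b_k\circ\rho^2,\qquad f_{\rho^2p_k}=f_{\sigma\rho^2p_k}=0
\]
for all $k\ge1$. Here the first identity uses $b_k\circ\alpha^2=b_k$ when $k$ is odd. So the left side of \eqref{eqSol2} is
\begin{align*}
&b_k(y)+(1-b_k(y))+0&&\text{if }x=p_k,\\
&(1-b_k(\tau y))+0+b_k(\tau y)&&\text{if }x=\rho p_k,\\
&0+b_k(\alpha\rho y)+(1-b_k(\tau^2y))&&\text{if }x=\rho^2p_k.
\end{align*}
Each of these is $1$.
\end{proof}

\begin{lemma}\label{lemRound}
Let $Y$ be a standard Borel space with a free Borel action of $\Gamma$. Suppose that $\theta\colon Y\to[0,1]$ is Borel and that, for all $x\in Y$,
\begin{equation}\label{eqTheta}
\theta(x)+\theta(\rho x)+\theta(\rho^2x)=1\qquad\text{and}\qquad\theta(x)+\theta(\sigma x)\ge\tfrac9{10}.
\end{equation}
Then $Y$ has a Borel perfect matching.
\end{lemma}

\begin{proof}
For adjacent vertices $v,w$ let $\theta(v,w)$ be the value of $\theta$ on the half-edge at $v$ that leads to $w$. Say that $v$ \emph{points to} $w$ if $\theta(v,w)>\frac12$. A vertex points to at most one of its neighbours.

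Let $p(v)$ be the neighbour $w$ that minimizes $\theta(v,w)$, with ties broken by a Borel linear order. Then $\theta(v,p(v))\le\frac13$, so $p(v)$ points to $v$. It follows that $p$ is injective and that $p(p(v))\ne v$. As $\GR(Y)$ is a forest, the orbits of $p$ partition the vertices into one-ended rays and two-ended lines.

For $v$ on a line put $t(v)=\theta(v,p^{-1}(v))$. Then
\[
t(p(v))\ge\tfrac9{10}-\tfrac12(1-t(v))=\tfrac25+\tfrac12t(v),
\]
and taking the infimum over the line gives $t\ge\frac45$. Let $q(v)$ be the neighbour of $v$ other than $p(v)$ and $p^{-1}(v)$. Then $\theta(v,q(v))\le\frac15$, so $q(v)$ points to $v$. Hence $q$ is injective. Also $q(v)$ is not in the image of $p$, because $q(v)=p(u)$ would force $u=v$. So $q(v)$ is the first vertex of a ray.

Match each vertex $v$ of a line with $q(v)$. Then match the vertices of each ray in consecutive pairs, beginning with the first one that is not yet covered. The result is a Borel perfect matching.
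\end{proof}

\begin{lemma}\label{lemAlt}
Let $M$ be a matching in a forest. Let $E_i$ be the set of vertices that can be reached from an uncovered vertex by an alternating path of even length at most $2i$. Suppose that $M$ has no augmenting path of length at most $4j+1$. Then $E_j$ is independent, and every neighbour of $E_j$ is matched to a vertex of $E_{j+1}$.
\end{lemma}

\begin{proof}
An alternating walk never backtracks, so in a forest it is a path. Suppose that $v,w\in E_j$ are adjacent, and let $P,Q$ be alternating paths that witness their membership. If $vw\notin M$ then $P$, the edge $vw$, and the reverse of $Q$ form an augmenting path of length at most $4j+1$. If $vw\in M$ then this edge is the last edge of both $P$ and $Q$, and gluing them along it gives a shorter augmenting path. So $E_j$ is independent.

All uncovered vertices are in $E_j$, so a neighbour $w$ of $v\in E_j$ has a partner $w'$. Either $w'=v$, or the path to $v$ can be prolonged by $w$ and $w'$. In both cases $w'\in E_{j+1}$.
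\end{proof}

\section{Counting paths in compact null sets}\label{secCount}

We give $G$ the bi-invariant metric in which the distance from $1$ to $g$ is the angle of $g$. We write $K^{(\delta)}$ for the closed $\delta$-neighbourhood of $K\subseteq G$. Let $P_\delta$ be the uniform probability density on the ball of radius $\delta$ about $1$, and put $\nu_\delta=\nu*P_\delta$. Let $\pi_\ell$ be the irreducible representation of $G$ of dimension $2\ell+1$, and let $\lambda$ be the regular representation of $\Gamma$. For $\gamma\in\Gamma$ let $|\gamma|$ be the number of occurrences of $\sigma$ in its reduced word.

We quote three results. The first is the spectral gap theorem of Bourgain and Gamburd \cite{BG08}, in the form of theorem~1.2 in \cite{BdS16}. The second is lemma~2.5 in \cite{BdS16}. The third is Haagerup's inequality \cite{Haa79}, which extends from free groups to virtually free groups by \cite{Jol90}.

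\begin{lemma}\label{lemBG}
Let $\mu$ be a finitely supported symmetric probability measure on $G$. Suppose that its support consists of matrices with algebraic entries and generates a dense subgroup. Then averaging over $\mu$ has norm less than $1$ on the functions in $L^2(G)$ of mean zero.
\end{lemma}

\begin{lemma}\label{lemFlat}
For every $\kappa>0$ there is an $\epsilon>0$ such that the following holds for all sufficiently small $\delta>0$. Let $\nu$ be a symmetric Borel probability measure on $G$ such that $\|\nu_\delta\|_2^2\ge\delta^{-1/2}$, and such that
\[
(\nu*\nu)(H^{(r)})\le\delta^{-\epsilon}r^\kappa
\]
for all $r\ge\delta$ and all proper closed connected subgroups $H$. Then $\|\nu_\delta*\nu_\delta\|_2\le\delta^\epsilon\|\nu_\delta\|_2$.
\end{lemma}

\begin{lemma}\label{lemRD}
There is a constant $C_0$ such that $\|\lambda(u)\|\le C_0(1+n)^{C_0}\|u\|_{\ell^2(\Gamma)}$ for every function $u$ supported on $\{\gamma\in\Gamma:|\gamma|\le n\}$.
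\end{lemma}

Let $\mathcal W_n$ be the set of products $s_n\cdots s_1$ with $s_i\in\{\sigma\rho,\sigma\rho^2\}$. By lemma~\ref{lemFree} these are $2^n$ distinct elements of $\Gamma$. The next lemma is the argument of Bourgain and Gamburd, arranged so that the constant $c$ depends on neither $n$ nor $S$.

\begin{lemma}\label{lemGap}
For every $h>0$ there is a $c>0$ such that the following holds for all sufficiently large $n$. If $u$ is the uniform probability measure on a set $S\subseteq\mathcal W_n$ with $|S|\ge e^{hn}$, then
\[
\limsup_{\ell\to\infty}\|\pi_\ell(u)\|\le e^{-cn}.
\]
\end{lemma}

\begin{proof}
Let $\mu=\check u*u$, where $\check u(\gamma)=u(\gamma^{-1})$. This measure is symmetric and is supported on $\{|\gamma|\le2n\}$. By lemma~\ref{lemRD}, for large $n$ we have $\|\lambda(\mu)\|=\|\lambda(u)\|^2\le e^{-hn/2}$. Consequently every atom of $\mu^{*m}$ has mass at most $e^{-hnm/2}$.

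Let $H$ be a proper closed connected subgroup of $G$, so that $H$ is abelian. Let $g\in G$, let $m\ge1$, and let $r\le e^{-16nm}$. Write $F$ for the part of the support of $\mu^{*m}$ that lies in $gH^{(r)}$. Any $\gamma,\gamma'\in F^{-1}F$ lie in $H^{(2r)}$, so
\[
\|\gamma\gamma'-\gamma'\gamma\|\le8r<5^{-8nm}.
\]
They also satisfy $|\gamma|,|\gamma'|\le4nm$, so the entries of $\gamma\gamma'-\gamma'\gamma$ lie in $5^{-8nm}\ZZ$. Therefore $\gamma$ and $\gamma'$ commute, and $F^{-1}F$ is contained in a cyclic group. As $|\gamma^j|\ge|j|$ for $\gamma$ of infinite order, we get $|F|\le8nm+3$. Thus
\begin{equation}\label{eqCoset}
\mu^{*m}(gH^{(r)})\le(8nm+3)e^{-hnm/2}.
\end{equation}

Put $\kappa=h/64$, let $\epsilon$ be given by lemma~\ref{lemFlat}, and let $J=\lceil2/\epsilon\rceil$. These depend only on $h$. Now fix $n$ and $S$, let $\ell$ be large, and put
\[
\delta=\frac1{2\ell},\qquad m_0=\Bigl\lceil\frac{\log(1/\delta)}{16n}\Bigr\rceil,\qquad\nu^{(j)}=\mu^{*2^jm_0}.
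\]
For $\delta\le r\le1$ we apply \eqref{eqCoset} with $m=\lfloor\log(1/r)/(16n)\rfloor$, the case $m=0$ being trivial. This shows that, for all $M\ge m_0$,
\[
\mu^{*M}(H^{(r)})\le\sup_{g}\mu^{*m}(gH^{(r)})\le C(h,n)\,r^\kappa .
\]
For large $\ell$ we have $C(h,n)\le\delta^{-\epsilon}$, so every $\nu^{(j)}$ satisfies the second hypothesis of lemma~\ref{lemFlat}.

The function $P_\delta$ is central, and $P_\delta\le C_1P_\delta*P_\delta$ for an absolute constant $C_1$. So whenever $\|\nu^{(j)}_\delta\|_2^2\ge\delta^{-1/2}$ we have
\[
\|\nu^{(j+1)}_\delta\|_2\le C_1\|\nu^{(j)}_\delta*\nu^{(j)}_\delta\|_2\le C_1\delta^\epsilon\|\nu^{(j)}_\delta\|_2.
\]
The norms $\|\nu^{(j)}_\delta\|_2$ do not increase with $j$, and the first of them is $O(\delta^{-3/2})$. Hence $\|\nu^{(J)}_\delta\|_2^2\le\delta^{-1/2}$ for large $\ell$.

Finally, $\pi_\ell(P_\delta)$ is a scalar within $\ell\delta=\frac12$ of $1$, and $\pi_\ell(\mu)=\pi_\ell(u)^*\pi_\ell(u)$. Parseval's identity gives
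\[
\tfrac14(2\ell+1)\,\|\pi_\ell(u)\|^{2^{J+2}m_0}\le\|\nu^{(J)}_\delta\|_2^2\le\delta^{-1/2},
\]
so $\|\pi_\ell(u)\|^{2^{J+2}m_0}\le4\delta^{1/2}$. Letting $\ell\to\infty$ proves the lemma with $c=2^{1-J}$.
\end{proof}

For $K\subseteq G$ and $x\in G$ let
\[
W_n(x,K)=\{s_n\cdots s_1\in\mathcal W_n:\ s_i\cdots s_1x\in K\text{ for }0\le i\le n\},
\]
and let $N_n(K)=\max_x|W_n(x,K)|$.

\begin{lemma}\label{lemGrowth}
If $K\subseteq G$ is compact and $\vol(K)=0$, then $N_n(K)\le e^{o(n)}$.
\end{lemma}

\begin{proof}
The sequence $N_n(K)$ is submultiplicative. If the lemma fails, then
\[
h=\lim_n\tfrac1n\log N_n(K)=\inf_n\tfrac1n\log N_n(K)>0.
\]
Let $S_n=\bigcup_xW_n(x,K)$, so that $|S_n|\ge e^{hn}$. We first show that
\begin{equation}\label{eqSn}
|S_n|=e^{(h+o(1))n}.
\end{equation}
Fix $k\ge1$. Then $N_k(K^{(\delta)})=N_k(K)$ for some $\delta>0$. Otherwise one set of $N_k(K)+1$ words would lie in $W_k(x_i,K^{(\delta_i)})$ for some points $x_i$ and some $\delta_i\to0$, and hence in $W_k(x,K)$ for a limit point $x$ of the $x_i$. Let $F$ be a finite $\delta$-net in $G$. Left translations are isometries, so each $W_n(x,K)$ is contained in $W_n(x',K^{(\delta)})$ for some $x'\in F$. Therefore
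\[
|S_n|\le|F|\,N_n(K^{(\delta)})\le|F|\,2^kN_k(K)^{\lfloor n/k\rfloor}.
\]
Letting $n\to\infty$ and then $k\to\infty$ gives \eqref{eqSn}.

Let $c$ be given by lemma~\ref{lemGap}. Fix $n$ so large that this lemma applies to $S_n$ and that $|S_n|\le e^{(h+c/2)n}$. Define an operator on $L^2(G)$ by
\[
T\xi(x)=\frac1{|S_n|}\sum_{w\in S_n}\xi(wx).
\]
By the Peter--Weyl theorem, $T$ is the sum of an operator $R$ of finite rank and an operator of norm at most $e^{-0.9cn}$. Let $\chi_\delta$ be multiplication by the indicator function of $K^{(\delta)}$. Since $K$ is compact and null, $\chi_\delta\to0$ strongly as $\delta\to0$, and so $\|\chi_\delta R\|\to0$. We may thus fix $\delta>0$ such that
\[
\|\chi_\delta T\chi_\delta\|\le e^{-0.8cn}.
\]

Given $m\ge1$, choose $x$ with $|W_{nm}(x,K)|\ge e^{hnm}$. Each word in $W_{nm}(x,K)$ is a concatenation of $m$ words from $S_n$, and it lies in $W_{nm}(x',K^{(\delta)})$ for every $x'$ within distance $\delta$ of $x$. For such $x'$ we get
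\[
\bigl((\chi_\delta T\chi_\delta)^m\one\bigr)(x')\ge e^{hnm}|S_n|^{-m}\ge e^{-cnm/2}.
\]
If $b>0$ is the volume of a ball of radius $\delta$, it follows that $b^{1/2}e^{-cnm/2}\le e^{-0.8cnm}$. This is false for large $m$.
\end{proof}

\begin{corollary}\label{corCompact}
Let $K\subseteq G$ be compact, null, and $\rho$-invariant. There is a function $\theta_K\colon K\to[0,1]$ such that
\begin{enumerate}
\item $\theta_K(x)+\theta_K(\rho x)+\theta_K(\rho^2x)=1$ for all $x\in K$, and
\item $\theta_K(x)+\theta_K(\sigma x)\ge\frac{19}{20}$ whenever $x,\sigma x\in K$.
\end{enumerate}
Moreover, $\theta_K(x)$ is obtained by applying one Borel function, the same for all $K$, to the set $\{\gamma\in\Gamma:\gamma x\in K\}$.
\end{corollary}

\begin{proof}
Consider the subforest of $\GR(G)$ induced on the vertices contained in $K$. At most $3N_n(K)$ of its vertices are at distance $n+1$ in it from a given vertex $v$. By lemma~\ref{lemGrowth} there is a probability measure $m_v$ on the component of $v$ such that $m_v(w)$ is proportional to $e^{-\dist(v,w)/100}$. If $v$ and $v'$ are adjacent in the subforest then $m_{v'}\ge e^{-1/50}m_v$.

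For $x\in K$ let $\Sigma(x)$ be the set of vertices in the component of $[x]$ that are reached from $[x]$ through the half-edge $x$. Put
\[
\theta_K(x)=m_{[x]}(\Sigma(x))+\tfrac13m_{[x]}([x]).
\]
Then (1) is clear. If $x,\sigma x\in K$ then $\Sigma(x)$ and $\Sigma(\sigma x)$ partition the component, so $\theta_K(x)+\theta_K(\sigma x)\ge e^{-1/50}>\frac{19}{20}$. The last assertion can be read off from the formula.
\end{proof}

\section{Proof of theorem~\ref{MAINa}}\label{secProof}

We state four propositions, deduce theorem~\ref{MAINa} from them, and then prove them in turn. In the first three, $H$ is a proper closed subgroup of $G$, $X=G/H$, and $X^{\free}$ is the set of points of $X$ with trivial stabilizer in $\Gamma$. Since $G$ is simple it acts faithfully on the connected analytic manifold $X$, so $X^{\free}$ is conull.

\begin{proposition}\label{prop1}
Some conull $\Gamma$-invariant Borel subset of $X^{\free}$ has a Borel perfect matching.
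\end{proposition}

\begin{proposition}\label{prop2}
Every null $\Gamma$-invariant Borel subset of $X^{\free}$ has a Borel perfect matching.
\end{proposition}

\begin{proposition}\label{prop3}
The set $X\setminus X^{\free}$ is the disjoint union of two $\Gamma$-invariant Borel sets, of which the first has a Borel perfect matching and the second has a $\Gamma$-equivariant Borel map to $Z$.
\end{proposition}

\begin{proposition}\label{prop4}
The sphere $S^{14}$ is a finite disjoint union of $(G\times G)$-invariant Borel sets, each of which has an equivariant Borel map to $G/H_1\times G/H_2$ for some proper closed subgroups $H_1,H_2$ of $G$.
\end{proposition}

\begin{proof}[Proof that propositions~\ref{prop1}--\ref{prop4} imply theorem~\ref{MAINa}]
Solutions can be chosen separately on invariant sets, and they pull back along equivariant maps. So by proposition~\ref{prop4} it suffices to find a Borel solution on $X_1\times X_2$, where $X_i=G/H_i$.

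Propositions~\ref{prop1}, \ref{prop2}, and~\ref{prop3} give invariant Borel partitions $X_i=X_i'\sqcup X_i''$ such that $X_i'$ has a Borel perfect matching $M_i$ and $X_i''$ has an equivariant Borel map to $Z$. On $X_1'\times X_2$ take $f(x,y)=\one_{M_1}(x)$. This is a solution, because
\[
\one_{M_1}(x)+\one_{M_1}(\sigma\rho x)+\one_{M_1}(\rho^2x)=1
\]
by \eqref{eqPM}. On $X_1''\times X_2'$ take $f(x,y)=\one_{M_2}(y)$. This is a solution, because
\[
\one_{M_2}(y)+\one_{M_2}(\rho y)+\one_{M_2}(\sigma\rho^2y)=1.
\]
On $X_1''\times X_2''$ take the pullback of the solution in lemma~\ref{lemZZ}. It is Borel since $Z\times Z$ is countable.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop1}]
The graph $\GR(X^{\free})$ is a trivalent Borel forest, and it preserves the measure that $\vol$ induces on its vertices. Functions on the vertices are $\rho$-invariant functions on $X$. On these, the operator $\mathsf A$ that averages over the three neighbours is the average over the symmetric set $\{\rho^i\sigma\rho^j\}$, which generates $\Gamma$. By lemmas~\ref{lemFree} and~\ref{lemBG}, $\mathsf A$ has norm $\eta<1$ on the functions of mean zero.

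Let $E$ be an independent Borel set of vertices of measure $b>0$, and let $b'$ be the measure of its set of neighbours. By the Cauchy--Schwarz inequality,
\[
b^2\le b'\,\|\mathsf A\one_E\|_2^2\le b'\bigl(b^2+\eta^2b(1-b)\bigr).
\]
Hence $b'\ge b$, so $b\le\frac12$, and the same inequality then gives $b'\ge Lb$ with $L=2/(1+\eta^2)>1$.

Let $M_n$ and $u_n$ be as in lemma~\ref{lemEL}, and let $E_j$ be the sets that lemma~\ref{lemAlt} attaches to $M_n$. Passing from a vertex to its partner preserves the measure. So
\[
\vol(E_{j+1})\ge L\vol(E_j)\qquad\text{whenever }4j+1<2n.
\]
Since $\vol(E_0)=u_n$, we get $u_n\le L^{-n/2}$, and $\sum_n nu_{n-1}<\infty$. By the Borel--Cantelli lemma, almost every vertex has one and the same partner in $M_n$ for all large $n$. Remove the $\Gamma$-orbits that meet the exceptional vertices. On what remains, the limit of the $M_n$ is a Borel perfect matching.
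\end{proof}

\begin{proof}[Proof of proposition~\ref{prop2}]
Let $Y\subseteq G$ be the preimage of the given set. It is null, and it is invariant under $\Gamma$ on the left and $H$ on the right. It suffices to find a Borel function $\theta\colon Y\to[0,1]$ that satisfies \eqref{eqTheta}. Indeed, $xH\mapsto\int_H\theta(xg)\,dg$ then satisfies \eqref{eqTheta} as well, and lemma~\ref{lemRound} applies to it.

For any positive numbers $\epsilon_1,\epsilon_2,\ldots$ the set $Y$ can be covered by compact sets $V_1,V_2,\ldots$ with $\vol(V_k)\le\epsilon_k$. To see this, cover $Y$ by a sequence of closed balls of total volume at most $\epsilon_1$. Then cut the sequence into consecutive finite blocks, in such a way that the balls from the $k$th block onward have total volume at most $\epsilon_k$.

For $j,k\ge1$ put $L_{j,k}=20\cdot2^{j+k}$, so that $\sum_{j,k}L_{j,k}^{-1}=\frac1{20}$. We identify $\rho$-invariant subsets of $G$ with sets of vertices of $\GR(G)$, and we write $\dist$ for the distance in this graph. By the previous paragraph we can choose, for each $j$, compact $\rho$-invariant sets $V_{j,1},V_{j,2},\ldots$ that cover $Y$ and are so small that
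\[
K_{j,k}=\{x\in G:\dist([x],V_{j,k})\le L_{j,k}\}=\bigcup_{|\gamma|\le L_{j,k}}\gamma V_{j,k}
\]
has volume at most $2^{-j}$ for every $k$.

For $x\in Y$ and $0<t<1$ let $k_j(x,t)$ be the least $k$ such that
\begin{equation}\label{eqThr}
\dist([x],V_{j,k})<tL_{j,k}.
\end{equation}
It exists because $x$ lies in one of the sets $V_{j,k}$. Put
\[
K(x,t)=\bigcap_{j\ge1}K_{j,k_j(x,t)}.
\]
This set is compact, null, and $\rho$-invariant. It contains $x$, and it depends only on $[x]$ and $t$. For each $\gamma\in\Gamma$ the condition $\gamma x\in K(x,t)$ is Borel in $(x,t)$. So by corollary~\ref{corCompact} the formula
\[
\theta(x)=\int_0^1\theta_{K(x,t)}(x)\,dt
\]
defines a Borel function on $Y$, and it satisfies the first condition in \eqref{eqTheta}.

The distances from $[x]$ and from $[\sigma x]$ to $V_{j,k}$ are either both infinite or differ by at most one. So the set of $t$ for which \eqref{eqThr} holds for exactly one of $x$ and $\sigma x$ has measure at most $L_{j,k}^{-1}$. Summing over $j$ and $k$, we find that $K(x,t)=K(\sigma x,t)$ for a set of $t$ of measure at least $\frac{19}{20}$. For such $t$ this compact set contains both $x$ and $\sigma x$. Part (2) of corollary~\ref{corCompact} now gives
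\[
\theta(x)+\theta(\sigma x)\ge\bigl(\tfrac{19}{20}\bigr)^2>\tfrac9{10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop3}]
The stabilizer $\Gamma_x$ of a point $x\in X$ lies in a conjugate of $H$. It is therefore virtually abelian, and so it is cyclic or infinite dihedral. In particular $x\mapsto\Gamma_x$ is a Borel map with countably many values. The points whose stabilizer is conjugate to a given group $\Lambda\ne1$ form an invariant Borel set. This set has an equivariant Borel map to $\Gamma/N$, where $N$ is the normalizer of $\Lambda$ in $\Gamma$.

If $\Lambda$ has order three then we may take $\Lambda=\langle\rho\rangle$. In that case $N=\Lambda$ and $\Gamma/N=Z$. It remains to show that $\Gamma/N$ has a perfect matching in all other cases.

The group $\Gamma$ acts by right multiplication on the trivalent tree $\GR(\Gamma)$, and a perfect matching of $\Gamma/N$ is the same as an $N$-invariant perfect matching of this tree. If $\Lambda$ has order two then $N=\Lambda$ inverts an edge. If $\Lambda$ is infinite then $N$ preserves the axis of $\Lambda$. Either way $N$ preserves a two-ended line. An element of order three fixes only one vertex, so it preserves no line. As the vertex stabilizers have order three, $N$ acts freely on the vertices.

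Match each vertex of the line with its neighbour off the line. What is left is a union of infinite rooted binary trees, which $N$ permutes freely. Choose a perfect matching of one tree in each orbit, and transport it by $N$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop4}]
Let $Q\subseteq G\times G$ be the stabilizer of a point of $S^{14}$, and let $H_1,H_2$ be its projections to the two factors. We claim that both are proper. Suppose that $H_1=G$. Then $Q\cap(G\times1)$ is normal in $G\times1$. It is not all of $G\times1$, which fixes no non-zero tensor, so it is trivial. Hence $Q$ embeds in the second factor. As $\dim Q\ge3$, it follows that $Q$ is the graph of an automorphism of $G$. A non-zero tensor fixed by $Q$ is then a non-zero intertwiner between irreducible representations of dimensions $3$ and $5$, which is impossible. The same argument shows that $H_2\ne G$.

A smooth action of a compact Lie group on a compact manifold has finitely many conjugacy classes of stabilizers (see chapter~IV of \cite{Bre72}). Choose one group $Q$ from each class. Let $T_Q$ be the set of points that have stabilizer $Q$ and are lexicographically least in their orbit under the compact normalizer of $Q$. This set is semialgebraic, and it meets every orbit of type $Q$ exactly once. So the maps
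\[
\bigl((G\times G)/Q\bigr)\times T_Q\to S^{14},\qquad(gQ,v)\mapsto gv,
\]
are continuous and injective, and their images partition $S^{14}$. By the Lusin--Souslin theorem the images are Borel, and so are the inverse maps. Composing each inverse with the projection to $G/H_1\times G/H_2$ gives the required equivariant map.
\end{proof}

\end{document}
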